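\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[Instability of V-states]{Instability of large-amplitude V-states for active scalar equations}
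\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $m\geqslant2$, the branch of $m$-fold V-states issued from the Rankine vortex becomes linearly and nonlinearly unstable, and that the number of unstable eigenvalues tends to infinity along it. This holds for a class of completely monotone kernels containing the Euler equation, the quasi-geostrophic shallow water equation and the generalized SQG equations with $0<\beta<1$. For the Euler equation, instability was known for Kirchhoff's ellipses and was an open problem for $m\geqslant3$. The main ingredients are an exact formula for the number of unstable eigenvalues and a compactness theorem for V-states of bounded Morse index.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the stability of rotating patches for the planar active scalar equation
\begin{equation}\label{ASE}
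\left\{\begin{array}{l}
\partial_t\omega+v\cdot\nabla\omega=0,\\[1mm]
v=\nabla^\perp\psi,\qquad \psi(t,\x)=\displaystyle\int_{\R^2}K(|\x-\y|)\,\omega(t,\y)\,\dd\y,
\end{array}\right.
\end{equation}
where $\nabla^\perp=(\partial_2,-\partial_1)$. Three kernels will serve as guiding examples.
\begin{enumerate}[$\triangleright$]
\item $K(t)=-\frac1{2\pi}\log t$ gives the 2D Euler equation.
\item $K(t)=c_\beta t^{-\beta}$, with $c_\beta>0$, gives the generalized surface quasi-geostrophic (gSQG) equation.
\item $K(t)=\frac1{2\pi}\mathbf K_0(\varepsilon t)$, with $\varepsilon>0$ and $\mathbf K_0$ the modified Bessel function, gives the quasi-geostrophic shallow water (QGSW) equation.
\end{enumerate}

A \emph{V-state} is a solution of the form $\omega(t)=\mathbf 1_{e^{i\Omega t}D}$. For the Euler equation, the first noncircular examples were Kirchhoff's ellipses. Families with $m$-fold symmetry were computed by Deem and Zabusky \cite{DZ} and obtained by bifurcation from the disc by Burbea \cite{Bur}, see also \cite{HMV}. Hassainia, Masmoudi and Wheeler \cite{HMW} continued them to global curves, and Huang, Tong and Zheng \cite{HTZ} recently constructed V-states with right-angle corners for $m\geqslant12$. Local branches for the gSQG and QGSW equations were found in \cite{HH,CCG,DHR}. Hmidi, Xue and Xue \cite{HXX} then showed that local branches exist for all $m$ as soon as $-K'$ is completely monotone and $K$ is suitably integrable at the origin. An account of the subject is given in \cite{Hm}.

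Much less is known about the stability of these solutions. Love \cite{Love} proved in 1893 that an ellipse is linearly unstable when its aspect ratio exceeds $3$, and his formula shows that more and more modes grow as the ellipse elongates. Guo, Hallstrom and Spirn \cite{GHS} proved nonlinear instability in this setting. Stability results, subject to a condition on the support or to a bound on the time, were obtained by Wan \cite{Wan} and Tang \cite{Tang} for ellipses of aspect ratio less than $3$, and by Choi and Jeong \cite{CJ} for $m$-fold perturbations of Burbea's patches near the disc. For $m\geqslant3$, the stability at finite amplitude has been explored numerically since the work of Burbea and Landau \cite{BL}, and the branches are expected to become unstable. This is recorded as an open problem by Castro, G\'omez-Serrano and Pascual-Caballo \cite[Section 1.2]{CGP}, who give a computer-assisted proof of linear instability for one traveling wave of the Burgers--Hilbert equation, a model for the case $m=3$. The obstacle is that the patches in question are neither explicit nor close to an explicit solution.

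The goal of this paper is to solve this problem for every $m$, and for the three models at once. We make the following assumptions.
\begin{enumerate}
\item[($\mathbf A1$)] \emph{Complete monotonicity}: $-K'$ is a nonzero completely monotone function on $(0,\infty)$.
\item[($\mathbf A2$)] \emph{Weak singularity}: $K(t)\to+\infty$ as $t\to0^+$, and there are $\beta\in(0,1)$ and $t_0>0$ such that $t\mapsto t^\beta K(t)$ is nondecreasing on $(0,t_0]$.
\end{enumerate}
These kernels belong to the class treated in \cite{HXX}. Fix $b>0$ and set
\begin{equation}\label{lambda}
\lambda_j\triangleq\int_{\T}K\big(2b|\sin\tfrac\eta2|\big)\cos(j\eta)\,\dd\eta,\qquad \Omega_j\triangleq\lambda_1-\lambda_j .
\end{equation}
It is proved in \cite[Lemma 2.1, Proposition 3.1 and Theorem 1.1]{HXX} that $(\lambda_j)_{j\geqslant1}$ is positive and strictly decreasing, and that a curve of $m$-fold V-states bifurcates from the disc $b\D$ at $\Omega=\Omega_m$.

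To state our results, we associate with a bounded domain $D$ and a real number $\Omega$ the functions
\[
\Psi\triangleq K*\mathbf 1_D+\tfrac\Omega2|\x|^2,\qquad V\triangleq-\nabla\Psi .
\]
The velocity in the rotating frame is $iV$. We write $\Gamma=\partial D$, and denote by $\n$ the outward normal, by $\tau=i\n$ the unit tangent and by $\sigma$ the arclength. Let $G_m$ be the dihedral group generated by $\x\mapsto\bar\x$ and $\x\mapsto e^{2i\pi/m}\x$, and let $\Sigma\triangleq\{0<\arg\x<\frac\pi m\}$.

\begin{definition}
A \emph{regular V-state} is a pair $(D,\Omega)$ such that $\Gamma$ is a $C^1$ Jordan curve, $D$ has area $\pi b^2$ and barycenter $0$, and
\begin{equation}\label{Vstate}
V=q\,\n\quad\text{on }\Gamma,\qquad\text{with } q>0 .
\end{equation}
It is called \emph{$m$-fold monotone} if moreover $D$ is invariant under $G_m$ and $\partial_\sigma|\x|<0$ on $\Gamma\cap\Sigma$. We denote the set of these V-states by $\mathcal M_m$. The \emph{$m$-fold branch} $\cC_m$ is the connected component of $(b\D,\Omega_m)$ in $\mathcal M_m\cup\{(b\D,\Omega_m)\}$.
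\end{definition}

The topology is given by the convergence of $\Omega$ and the $C^1$ convergence of parametrizations of $\Gamma$. The function $q$ is the speed of the fluid along the boundary in the rotating frame. We do not require $D$ to be star-shaped.

We shall see that $\Gamma$ is analytic, and that the linearized equation for a normal displacement $f$ of the boundary reads
\begin{equation}\label{lin}
\partial_tf=\cL f\triangleq-\partial_\sigma Lf,\qquad Lf\triangleq qf-Sf,\qquad Sf(\x)\triangleq\int_\Gamma K(\x-\y)f(\y)\,\dd\sigma(\y).
\end{equation}
The quadratic form
\[
Q(f)\triangleq\int_\Gamma f\,Lf\,\dd\sigma
\]
is, up to its sign, the second variation of the energy in the rotating frame. For $(D,\Omega)\in\mathcal M_m$, let $\cN(D)$ be the number of eigenvalues of $\cL$ with positive real part in the space of $m$-fold symmetric functions, counted with geometric multiplicity. Here is the main result.

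\begin{theorem}\label{thm:main}
Assume $(\mathbf A1)$--$(\mathbf A2)$, and let $b>0$ and $m\geqslant2$.
\begin{enumerate}[(1)]
\item Near $(b\D,\Omega_m)$, the branch $\cC_m$ is one half of the local bifurcation curve, and $\cN=0$ on it.
\item The branch $\cC_m$ is not compact. For every $N\in\N$, all its elements outside some compact subset satisfy $\cN(D)>N$.
\item All the elements of $\cC_m$ outside some compact subset are nonlinearly unstable, in the sense of Theorem \ref{thm:count}-(2) below.
\end{enumerate}
\end{theorem}

It rests on two results which do not refer to the branch. The first one shows that Kelvin's energy criterion is both necessary and sufficient for spectral stability in the $m$-fold class.

\begin{theorem}\label{thm:count}
Assume $(\mathbf A1)$--$(\mathbf A2)$ and let $(D,\Omega)\in\mathcal M_m$, $m\geqslant 2$.
\begin{enumerate}[(1)]
\item On $m$-fold symmetric functions, every eigenvalue of $\cL$ is real or purely imaginary, and $\cN(D)$ is the maximal dimension of a subspace of
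\[
Z\triangleq\Big\{f\in L^2(\Gamma)\ \text{invariant under }G_m:\ \int_\Gamma f\,\dd\sigma=\int_\Gamma|\x|^2f\,\dd\sigma=0\Big\}
\]
on which $Q$ is negative definite.
\item Suppose that $\cN(D)\geqslant1$ and let $\lambda$ be the largest of the real eigenvalues. For every $k\geqslant2$ there is an $m$-fold patch solution $(\mathbf 1_{D_t})_{t\leqslant0}$ of \eqref{ASE} such that $D_0$ is not a rotation of $D$ and
\[
\partial D_t=e^{i\Omega t}\big\{\x+h(t,\x)\n(\x):\ \x\in\Gamma\big\},\qquad \|h(t)\|_{C^k}\leqslant Ce^{\lambda t}.
\]
Thus patches arbitrarily close to $D$ in $C^k$ move to a fixed $L^1$ distance from all the rotations of $D$.
\end{enumerate}
\end{theorem}

The second one concerns arbitrary regular V-states. If $D$ is invariant under a finite group $G\subset O(2)$, possibly trivial, the \emph{Morse index} $\ind_G(D,\Omega)$ is the maximal dimension of a space of $G$-invariant functions on which $Q$ is negative definite.

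\begin{theorem}\label{thm:compact}
Assume $(\mathbf A1)$--$(\mathbf A2)$ and fix $b$, $G$ and $N$. Every sequence of noncircular, $G$-invariant, regular V-states with $\ind_G\leqslant N$ has a subsequence converging to a regular V-state.
\end{theorem}

\begin{remark}\label{rem:quant}
By Theorem \ref{thm:count} we have $\ind_{G_m}\leqslant\cN+2$ on $\mathcal M_m$. Hence every $m$-fold monotone V-state, whether it lies on $\cC_m$ or not, has more than $N$ unstable eigenvalues as soon as its perimeter, its aspect ratio $\max_\Gamma|\x|/\min_\Gamma|\x|$, or $1/\min_\Gamma q$ exceeds a constant depending only on $K,b,m,N$. We do not compute these constants, nor do we identify the limiting shapes. The gSQG equations with $\beta\geqslant1$ are not covered.
\end{remark}

Let us describe the proofs. The operator $\cL$ exchanges even and odd functions. Complete monotonicity allows us to write the kernel of $S$ on odd functions as a superposition of Dirichlet heat kernels of the sector $\Sigma$. This kernel is therefore positive, and the rotation of a monotone V-state is the ground state of $L$ among odd functions. The linearized equation is then a separable Hamiltonian system, and our count of the unstable modes follows the scheme of Lin and Zeng \cite{LZ}. For the nonlinear statement we seek the solution as a power series in $e^{\lambda t}$, as in the parameterization method \cite{CFL}. No derivative is lost, because $(j\lambda-\cL)^{-1}$ gains one derivative uniformly in $j$.

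The main difficulty is Theorem \ref{thm:compact}. We show that compactness can be lost only if $\min q\to0$, and that a point where $q$ is small produces negative directions of $Q$ at many scales. The idea that the Morse index diverges near stagnation is due to Plotnikov \cite{Plo} for water waves; see also \cite{BDT}, and \cite{Lin} for the instability of large solitary waves. For the logarithmic kernel, negative directions near a singular point have been used to prove the regularity of extremal free boundaries \cite{MW,CKT,CWW}. For the fractional Laplacian, certain symmetric singular solutions are shown to be unstable in \cite{AS}. Here we have no information on the shape of the boundary near the point, and for power kernels the two terms of $Q$ have the same scaling, so that constants matter. The key is to test $Q$ with the weight $|\x|^{-1}K(\x)^{-1/2}$ centered at that point. Once a positive semidefinite kernel has been removed, the resulting double integral has a pointwise sign whatever the geometry, see Lemma \ref{lem:pointwise}. This replaces any blow-up analysis.

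Section \ref{sec:lin} contains the linear theory. Section \ref{sec:index} is devoted to the Morse index. The three theorems are proved in Section \ref{sec:proof} and applied to the models in Section \ref{sec:appl}. Some auxiliary results are gathered in Section \ref{sec:tools}.

\medskip
\noindent\textbf{Notation.}
\begin{enumerate}[$\bullet$]
\item We identify $\R^2$ with $\C$, and $\x\cdot\y$ is the real scalar product. We write $K(\x)=K(|\x|)$, $\T=\R/2\pi\mathbb Z$, and $\D$ is the unit disc.
\item We decrease $t_0$ so that $K\geqslant1$ on $(0,t_0]$, and we set $r_0\triangleq\frac1{10}\min\{t_0,b\}$. On $(0,t_0]$ the function $K(t)$ is decreasing and $tK(t)$ is increasing. This will be used without further mention.
\item The letters $c,C$ stand for positive constants whose values may vary.
\end{enumerate}

\section{Rotating patches and linearization}\label{sec:lin}

In this section we establish the smoothness of regular V-states, derive \eqref{lin}, and count the unstable eigenvalues.

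\subsection{Boundary equation}
Let $D$ be bounded by a positively oriented $C^1$ embedding $\gamma:\T\to\R^2$. The Gauss--Green theorem gives
\begin{equation}\label{Vformula}
V(\x)+\Omega\x=\int_D\nabla_\y K(\x-\y)\,\dd\y=\int_\Gamma K(\x-\y)\n(\y)\,\dd\sigma(\y).
\end{equation}
Consequently,
\begin{equation}\label{Udef}
iV\circ\gamma=U[\gamma]-i\Omega\gamma,\qquad U[\gamma](s)\triangleq\int_{-\pi}^{\pi}K\big(\gamma(s+\eta)-\gamma(s)\big)\gamma'(s+\eta)\,\dd\eta .
\end{equation}
The map $U$ is analytic by Lemma \ref{lem:U}. We combine this with a version of Angenent's parameter trick \cite{An}.

\begin{lemma}\label{lem:analytic}
The boundary of a regular V-state is real analytic, and $q$ is smooth.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:analytic}]
Let $\gamma$ parametrize $\Gamma$ with constant speed $\rho$, and put $u_0=\gamma'$. For $u\in C(\T;\R^2)$ close to $u_0$, let $\gamma_u$ be the primitive of $u-\frac1{2\pi}\int_\T u$ having the same mean as $\gamma$. Set
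\[
\mathcal T(u)\triangleq\rho\,\frac{U[\gamma_u]-i\Omega\gamma_u}{|U[\gamma_u]-i\Omega\gamma_u|}.
\]
By Lemma \ref{lem:U}, $\mathcal T$ is analytic near $u_0$ and $\mathcal T'(u_0)$ is compact. By \eqref{Vstate}, the translates $u_a=u_0(\cdot+a)$ are fixed points of $\mathcal T$ for small $a$.

The Fej\'er operators converge strongly to the identity on $C(\T)$, so one of them, say $\Pi$, satisfies $\|(\mathrm{Id}-\Pi)\mathcal T'(u_0)\|<1$. Then $u\mapsto u-(\mathrm{Id}-\Pi)\mathcal T(u)$ is an analytic diffeomorphism near $u_0$. It sends $u_a$ to the trigonometric polynomial $(\Pi u_0)(\cdot+a)$, which is analytic in $a$. Hence $a\mapsto u_a\in C(\T;\R^2)$ is analytic near $0$, and $u_0$ is an analytic function. Finally $q\circ\gamma=|U[\gamma]-i\Omega\gamma|$ is smooth by Lemma \ref{lem:U}.
\end{proof}

\subsection{Linearization}
Fix a regular V-state and denote by $\kappa$ the curvature of $\Gamma$. For a small function $h$ on $\Gamma$, let $\Psi_h$ be the function $\Psi$ associated with the domain bounded by $\gamma_h\triangleq\gamma+h\n$. We have
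\[
-i\partial_\sigma\gamma_h=(1+\kappa h)\n-(\partial_\sigma h)\tau .
\]
The patch bounded by $e^{i\Omega t}\gamma_{h(t)}$ solves \eqref{ASE} when the normal velocity of its boundary is that of the fluid, that is, when
\begin{equation}\label{contour}
(1+\kappa h)\,\partial_th=\mathcal G(h),\qquad
\mathcal G(h)\triangleq\big(U[\gamma_h]-i\Omega\gamma_h\big)\cdot(-i\partial_\sigma\gamma_h)=\partial_\sigma(\Psi_h\circ\gamma_h).
\end{equation}
Let us compute the derivative of $\mathcal G$ at $0$. In normal coordinates,
\[
(\Psi_{\epsilon h}-\Psi)(\x)=\int_\Gamma\int_0^{\epsilon h(\y)}K\big(\x-\y-u\n(\y)\big)\big(1+u\kappa(\y)\big)\,\dd u\,\dd\sigma(\y).
\]
Since $K(t)\leqslant Ct^{-\beta}$ near $0$, $\Psi$ is of class $C^1$, and $\nabla\Psi=-q\n$ on $\Gamma$, we obtain uniformly
\[
\Psi_{\epsilon h}\circ\gamma_{\epsilon h}=\Psi|_\Gamma+\epsilon(Sh-qh)+o(\epsilon).
\]
Therefore $\mathcal G'(0)=\cL$, which is \eqref{lin}.

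The normal component of the rotation field is
\[
g\triangleq(i\x)\cdot\n=-\tfrac12\partial_\sigma|\x|^2 .
\]
It vanishes identically only for the disc. As $K$ is radial, we have $(i\x)\cdot\nabla_\x K(\x-\y)=-\operatorname{div}_\y\big(K(\x-\y)\,i\y\big)$. Integrating over $D$ gives $(i\x)\cdot\nabla\Psi=-Sg$ on $\Gamma$, that is,
\begin{equation}\label{Lg}
Lg=0 .
\end{equation}

\begin{lemma}\label{lem:resolvent}
Let $(D,\Omega)$ be a regular V-state and $k\in\N$.
\begin{enumerate}[(1)]
\item The operator $S$ is compact on $L^2(\Gamma)$ and on $C^k(\Gamma)$. Every $L^2$ eigenfunction of $\cL$ is smooth.
\item For every $\mu\in\C$, the operator $\mu-\cL:C^{k+1}\to C^k$ is Fredholm of index zero. For all large real $\mu$,
\begin{equation}\label{resolvent}
\|f\|_{C^{k+1}}+\mu\|f\|_{C^k}\leqslant C\|(\mu-\cL)f\|_{C^k},
\end{equation}
with $C$ independent of $\mu$. If $D$ is $m$-fold symmetric, the same holds on $m$-fold symmetric functions.
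\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:resolvent}]
(1) In a smooth parametrization, $Sf(s)=\int_{-\pi}^\pi a(s,\eta)f(s+\eta)\dd\eta$. The function $a$ is periodic, smooth for $\eta\neq0$, and $\|a(\cdot,\eta)\|_{C^k}\leqslant C_k|\eta|^{-\beta}$ by \eqref{kernelbound}. Cutting off smoothly near $\eta=0$, we write $S=S'+S''$, where $S'$ has arbitrarily small norm on $L^2$ and on $C^k$, and $S''$ has a smooth kernel. This proves the compactness.

Moreover $q-S'$ is invertible on both spaces. Hence $f\in L^2$ and $Lf\in C^k$ imply $f\in C^k$. If $f\in L^2$ solves $\partial_\sigma Lf=-\mu f$, then $Lf$ is continuous, and the smoothness of $f$ follows by induction.

(2) Let $\mu>0$. In the variable $y$ defined by $\dd y=\dd\sigma/q$, the equation $\mu f+\partial_\sigma(qf)=\varphi$ becomes $(\mu+\partial_y)(qf)=q\varphi$. Its unique periodic solution is
\[
(qf)(y)=\int_0^\infty e^{-\mu y'}(q\varphi)(y-y')\,\dd y' .
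\]
Thus $f\mapsto\mu f+\partial_\sigma(qf)$ is invertible and satisfies \eqref{resolvent}. Each operator $\mu'-\cL$, $\mu'\in\C$, is a compact perturbation of it. Finally, the splitting of $S$ gives
\[
\|\partial_\sigma Sf\|_{C^k}\leqslant\epsilon\|f\|_{C^{k+1}}+C_\epsilon\|f\|_{C^k}\qquad\text{for all }\epsilon>0,
\]
and this term is absorbed when $\epsilon$ is small and $\mu$ is large.
\end{proof}

\subsection{Odd perturbations}
Assume now that $D$ is invariant under $G_m$. The space of $m$-fold symmetric functions in $L^2(\Gamma)$ splits as $H_e\oplus H_o$, according to the parity under $\x\mapsto\bar\x$. The operator $L$ preserves the parity, $\partial_\sigma$ reverses it, and $g\in H_o$. Let $\nu_1(D,\Omega)$ be the largest eigenvalue of the compact self-adjoint operator
\[
T\triangleq q^{-1/2}Sq^{-1/2}:H_o\to H_o .
\]

\begin{lemma}\label{lem:odd}
The eigenvalue $\nu_1$ is simple. If $D$ is not a disc, then $1$ is an eigenvalue of $T$, and $\nu_1=1$ if and only if $g$ has a strict constant sign on $\Gamma\cap\Sigma$. In that case the kernel of $L$ in $H_o$ is spanned by $g$, and the restriction $L_o$ of $L$ to $H_o\cap g^\perp$ is positive and invertible.
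\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:odd}]
We identify $H_o$ with $L^2(\Gamma\cap\Sigma)$. The kernel of $S$ becomes
\begin{equation}\label{Kodd}
K_{\mathrm{odd}}(\x,\y)\triangleq\sum_{R\in G_m}\det(R)\,K(\x-R\y),
\end{equation}
which is positive by Lemma \ref{lem:positive}. By the Perron--Frobenius theorem \cite[Theorem XIII.43]{RS}, the norm of $T$ is a simple eigenvalue with a positive eigenfunction. By orthogonality, no other eigenvalue has an eigenfunction of constant sign.

According to \eqref{Lg}, $q^{1/2}g$ is an eigenfunction for the eigenvalue $1$. This gives the equivalence, the sign being strict at every point because $qg=Sg$. The last assertion follows from $L=q^{1/2}(\mathrm{Id}-T)q^{1/2}$.
\end{proof}

\subsection{Counting the unstable eigenvalues}

\begin{proposition}\label{prop:count}
The statement (1) of Theorem \ref{thm:count} holds.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:count}]
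For a function $f$ with zero mean, let $If$ be its primitive with zero mean. If $f\in H_e$ has zero mean, then $If\in H_o$ and
\[
\langle If,g\rangle=\tfrac12\int_\Gamma|\x|^2f\,\dd\sigma .
\]
Thus $f\in Z$ if and only if $If\perp g$. By Lemma \ref{lem:odd}, the formula
\[
B(f,\varphi)\triangleq\langle L_o^{-1}If,I\varphi\rangle
\]
defines a compact symmetric form on $Z$, with $B(f,f)>0$ for $f\ne0$. We extend $Q$ and $B$ to Hermitian forms.

Let $\lambda\neq0$. For $f=f_e+f_o$, the equation $\cL f=\lambda f$ reads
\begin{equation}\label{system}
\lambda f_e=-\partial_\sigma Lf_o,\qquad \lambda f_o=-\partial_\sigma Lf_e .
\end{equation}
By the second equation, $f$ is determined by $f_e$. The first one says that $f_e$ has zero mean and that $Lf_o=-\lambda If_e$. Equivalently, $f_e\in Z$ and $f_o+\lambda L_o^{-1}If_e$ is a multiple of $g$. Testing the second equation against $I\varphi$, we get
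\begin{equation}\label{pencil}
Q(f_e,\varphi)+\lambda^2B(f_e,\varphi)=0\qquad\text{for all }\varphi\in Z .
\end{equation}
Conversely, if $f_e\in Z$ solves \eqref{pencil}, then $Lf_e-\lambda^2IL_o^{-1}If_e$ is a linear combination of $1$ and $|\x|^2$. After differentiation, we see that $f_o\triangleq-\lambda^{-1}\partial_\sigma Lf_e$ differs from $-\lambda L_o^{-1}If_e$ by a multiple of $g$. Hence \eqref{system} holds.

The eigenspace of $\lambda$ is therefore isomorphic to the kernel of $Q+\lambda^2B$ on $Z$. Taking $\varphi=f_e$ shows that $\lambda^2$ is real, and
\[
\cN(D)=\sum_{\mu>0}\dim\ker\big((Q+\mu B)|_Z\big).
\]

Let $e_1(\mu)\leqslant e_2(\mu)\leqslant\cdots$ be the min-max values of $Q+\mu B$ on $Z$. They are continuous and nondecreasing in $\mu$. Since $S$ and $B$ are compact, those lying below $\min q$ are eigenvalues. Since $B>0$, the inequality $e_j(\mu')<\min q$ implies $e_j(\mu)<e_j(\mu')$ for $\mu<\mu'$.

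We claim that $e_1(\mu)>0$ for large $\mu$. Otherwise there are $\mu_l\to\infty$ and unit vectors $f_l$ with $(Q+\mu_lB)(f_l)\leqslant0$. Then $B(f_l,f_l)\to0$, so $f_l\rightharpoonup0$ and $\liminf Q(f_l)\geqslant\min q$, a contradiction.

It follows that $e_j$ has exactly one zero in $(0,\infty)$ if $e_j(0)<0$, and none otherwise. This proves the proposition.
\end{proof}

\section{Analysis of the Morse index}\label{sec:index}

We now prove that a boundary point where $q$ is small forces a large Morse index. All the constants in this section are independent of the shape of $D$.

\subsection{A pointwise inequality}
For $0<|\y|\leqslant|\x|\leqslant r_0$, $\x\neq\y$, we define
\begin{align*}
w(\x)&\triangleq\frac1{|\x|\sqrt{K(\x)}},\qquad\qquad P(\x,\y)\triangleq w(\x)^2K(\y),\\
W(\x,\y)&\triangleq\big(w(\x)^2+w(\y)^2\big)K(\x-\y)-w(\x)^2K(\y)-w(\y)^2K(\x),
\end{align*}
and we extend $P$ and $W$ symmetrically in $(\x,\y)$.

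\begin{lemma}\label{lem:pointwise}
The kernel $P$ is positive semidefinite. Moreover, for $|\y|\leqslant|\x|$,
\begin{equation}\label{pointwise}
|W(\x,\y)+P(\x,\y)|\leqslant2w(\x)w(\y)K(\x-\y)-\frac{K(\x)}{|\x||\y|K(\y)} .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:pointwise}]
The function $\chi\triangleq K/w^2=(|\x|K)^2$ increases with $|\x|$. Hence
\[
P(\x,\y)=w(\x)^2w(\y)^2\min\{\chi(\x),\chi(\y)\}=\int_0^\infty\big(w^2\mathbf 1_{\chi>u}\big)(\x)\,\big(w^2\mathbf 1_{\chi>u}\big)(\y)\,\dd u,
\]
which is positive semidefinite. Next, put
\[
t\triangleq\frac{|\y|}{|\x|},\qquad a\triangleq\frac{w(\x)}{w(\y)},\qquad k\triangleq\frac{K(\x-\y)}{K(\x)} .
\]
The monotonicity of $K(r)$ and $rK(r)$, together with $(1-t)|\x|\leqslant|\x-\y|\leqslant(1+t)|\x|$, gives
\[
t\leqslant a\leqslant1,\qquad (1-t)k\leqslant1\leqslant(1+t)k .
\]
Since $W+P=w(\y)^2K(\x)\big((1+a^2)k-1\big)$, we find
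\begin{align*}
2w(\x)w(\y)K(\x-\y)-|W+P|&=w(\y)^2K(\x)\min\big\{1-(1-a)^2k,\ (1+a)^2k-1\big\}\\
&\geqslant t\,w(\y)^2K(\x).
\end{align*}
This is \eqref{pointwise}.
\end{proof}

\subsection{A negative direction at each scale}

\begin{proposition}\label{prop:one}
Let $M>0$. There are $\Lambda\geqslant2$, $c_0>0$ and $\ell_0\in(0,r_0/\Lambda]$, depending only on $K,b,M$, with the following property. Let $(D,\Omega)$ be a regular V-state with $|\Omega|\leqslant M$, let $\x_0\in\Gamma$, and assume $q(\x_0)\leqslant\ell\leqslant\ell_0$. Then there is a bounded function $f\geqslant0$ on $\Gamma$, supported in $\{\ell\leqslant|\x-\x_0|\leqslant\Lambda\ell\}$, such that
\[
\int_\Gamma f\,\dd\sigma=1\qquad\text{and}\qquad Q(f)\leqslant-c_0K(\ell).
\]
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:one}]
We take $\Lambda=2^p$, with $p$ to be chosen, and we set $\ell_0=r_0/\Lambda$ and $\ell^*=\Lambda\ell$. The constants $C,C_1,C_2$ below do not depend on $p$. In coordinates centered at $\x_0$, the identity \eqref{Vformula} gives
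\begin{equation}\label{Vdiff}
V(\x)=V(0)-\Omega\x+\int_D\nabla_\y\big[K(\x-\y)-K(\y)\big]\dd\y,\qquad |V(0)|\leqslant\ell .
\end{equation}
Let $A\triangleq\{\ell<|\x|<\ell^*\}$ and $\Gamma_A\triangleq\Gamma\cap A$. The curve $\Gamma$ is analytic, passes through $0$ and encloses the area $\pi b^2$. Thus it meets every circle $|\x|=r\leqslant r_0$ in a finite nonempty set. By \eqref{P3},
\begin{equation}\label{qbound}
q(\x)\leqslant C_1|\x|K(\x)\qquad\text{on }\Gamma_A .
\end{equation}

\emph{Step 1: long pieces of boundary.} Consider the sets $\Gamma_r\triangleq\Gamma\cap\{r<|\x|<2r\}$ for $r=2^j\ell$, $0\leqslant j<p$. If one of them has length $|\Gamma_r|\geqslant8C_1r$, then $f=\mathbf 1_{\Gamma_r}/|\Gamma_r|$ satisfies
\[
Q(f)\leqslant\tfrac14K(2r)-K(4r)\leqslant-\tfrac12K(4r)\leqslant-\tfrac1{4\Lambda}K(\ell),
\]
and we are done. We may thus assume that $|\Gamma_r|\leqslant8C_1r$ for all these $r$. Then
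\begin{equation}\label{coarea}
\int_\ell^{\ell^*}\varphi(r)\,\dd r\leqslant\int_{\Gamma_A}\varphi(|\x|)\,\dd\sigma\leqslant C\int_\ell^{\ell^*}\varphi(r)\,\dd r .
\end{equation}
The first inequality holds for every $\varphi\geqslant0$, by the coarea formula. The second one holds when $\varphi>0$ varies by a factor of at most $4$ on each dyadic interval.

\emph{Step 2: localization of the speed.} We claim that for $\x\in\Gamma_A$,
\begin{equation}\label{qloc}
\begin{gathered}
q(\x)=\int_{\Gamma_A}\big[K(\x-\y)-K(\y)\big]\,\n(\x)\cdot\n(\y)\,\dd\sigma(\y)+E(\x),\\
|E(\x)|\leqslant C\big(\ell K(\ell)+|\x|K(\ell^*)\big).
\end{gathered}
\end{equation}
To see this, take the scalar product of \eqref{Vdiff} with $\n(\x)$ and apply the Gauss--Green theorem in $D\cap A$. The part of the boundary lying on $\Gamma$ gives the integral in \eqref{qloc}. The other terms are estimated as follows.
\begin{enumerate}[$\bullet$]
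\item The terms $V(0)$ and $\Omega\x$ satisfy the required bound because $K\geqslant1$.
\item The disc $|\y|<\ell$ and the circle $|\y|=\ell$ contribute at most $C\ell K(\ell)$, by \eqref{P1}.
\item Suppose that $|\x|\leqslant\ell^*/2$. The circle $|\y|=\ell^*$ contributes at most $C\ell^*|\x||K'(\ell^*/2)|\leqslant C|\x|K(\ell^*)$. The region $|\y|>\ell^*$ obeys the same bound, by \eqref{P2}.
\item Suppose that $|\x|>\ell^*/2$. We apply \eqref{P1} to the circle $|\y|=\ell^*$ and to the region $\ell^*<|\y|<2\ell^*$, and \eqref{P2} to the region $|\y|>2\ell^*$. This gives $C\ell^*K(\ell^*)\leqslant 2C|\x|K(\ell^*)$.
\end{enumerate}

\emph{Step 3: the test function.} Insert \eqref{qloc} in $Q(w\mathbf 1_{\Gamma_A})$ and symmetrize in $(\x,\y)$:
\begin{align*}
Q(w\mathbf 1_{\Gamma_A})={}&\int_{\Gamma_A}Ew^2\,\dd\sigma\\
&+\frac12\iint_{\Gamma_A\times\Gamma_A}\Big(\n(\x)\cdot\n(\y)\,W(\x,\y)-2w(\x)w(\y)K(\x-\y)\Big)\dd\sigma\,\dd\sigma .
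\end{align*}
By Lemma \ref{lem:pointwise}, the integral of $\n(\x)\cdot\n(\y)P(\x,\y)$ is nonnegative. So the right-hand side does not decrease when $W$ is replaced by $W+P$. Using $|\n(\x)\cdot\n(\y)|\leqslant1$, then \eqref{pointwise}, and then \eqref{coarea} in each variable, we obtain
\[
Q(w\mathbf 1_{\Gamma_A})\leqslant\int_{\Gamma_A}|E|w^2\,\dd\sigma-J,\qquad
J\triangleq\int_\ell^{\ell^*}\int_{r'}^{\ell^*}\frac{K(r)}{K(r')}\,\frac{\dd r}{r}\,\frac{\dd r'}{r'} .
\]
The inequalities $K(r)/K(r')\geqslant r'/r$ and $K(r)\geqslant K(\ell^*)$ give
\begin{equation}\label{Jbounds}
J\geqslant\log\Lambda-1\qquad\text{and}\qquad J\geqslant\int_\ell^{\ell^*}\frac{K(\ell^*)}{K(r)}\log\Big(\frac{\ell^*}r\Big)\frac{\dd r}r .
\end{equation}
By $(\mathbf A2)$ we have $\ell K(\ell)\leqslant(\ell/r)^{1-\beta}\,rK(r)$ for $\ell\leqslant r\leqslant\ell^*$. Hence \eqref{coarea} and \eqref{qloc} yield
\[
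\int_{\Gamma_A}|E|w^2\,\dd\sigma\leqslant C_2+C_2\int_\ell^{\ell^*}\frac{K(\ell^*)}{K(r)}\frac{\dd r}r\leqslant C_2+2C_2^2+\frac J2 .
\]
For the last inequality we separated the regions where $\log(\ell^*/r)$ is smaller and larger than $2C_2$, and we used the second bound in \eqref{Jbounds}.

By the first bound in \eqref{Jbounds}, we can fix $p$ so large that $Q(w\mathbf 1_{\Gamma_A})\leqslant-1$. Finally,
\[
\int_{\Gamma_A}w\,\dd\sigma\leqslant\frac{C\log\Lambda}{\sqrt{K(\ell^*)}}\leqslant\frac{C\sqrt\Lambda\,\log\Lambda}{\sqrt{K(\ell)}} .
\]
It remains to divide $w\mathbf 1_{\Gamma_A}$ by its integral.
\end{proof}

\subsection{Superposition of scales}

\begin{proposition}\label{prop:many}
Let $M>0$, $N\geqslant1$, and let $G\subset O(2)$ be a finite group. There is $\delta>0$ such that every $G$-invariant regular V-state with $|\Omega|\leqslant M$ and $\min_\Gamma q\leqslant\delta$ satisfies $\ind_G\geqslant N$.
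\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:many}]
Let $d$ be the order of $G$, and fix $H>1$ with $4(N+1)H^{-1/2}\leqslant\frac{c_0}{4d}$. Let $\ell_1\leqslant\ell_0$ be small. As $K(0^+)=\infty$, we can choose $\ell_2,\dots,\ell_{N+1+d}>0$ such that
\[
8\Lambda\ell_{j+1}<\ell_j,\qquad K(\ell_{j+1})\geqslant HK(\ell_j).
\]
Put $\delta=\ell_{N+1+d}$ and suppose that $q(\x_0)\leqslant\delta$. Let $f_j$ be given by Proposition \ref{prop:one} at the scale $\ell_j$.

The intervals $[\ell_j/2,2\Lambda\ell_j]$ are disjoint. Hence we can select $N+1$ of them which contain none of the numbers $|R\x_0-\x_0|$, $R\in G$. From now on we only use the selected indices. Define the $G$-invariant functions
\[
F_j\triangleq\Big(\sum_{R\in G}(f_j\circ R)^2\Big)^{1/2},\qquad \varphi_j\triangleq\frac{F_j}{\int_\Gamma F_j\,\dd\sigma}.
\]
Thanks to the selection, the supports of $\varphi_j$ and $\varphi_k$ are at distance at least $\ell_j/4$ when $j<k$.

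The kernel may be negative at large distances, and we have no bound on the diameter of $D$. We therefore write
\[
K=K^++K^-,\qquad K^-\triangleq\min\{K,K(t_0)\}.
\]
Then $K^+\geqslant0$, and $K^-$ is globally Lipschitz because $|K'|$ is nonincreasing. Let $Q^+$ be the form obtained from $Q$ by replacing $K$ with $K^+$ in $S$, the function $q$ being unchanged. If $\ell_1$ is small, then
\[
Q^+(f_j)=Q(f_j)+K(t_0)\leqslant-\tfrac{c_0}2K(\ell_j).
\]
By the Cauchy--Schwarz inequality, $F_j(\x)F_j(\y)\geqslant\sum_Rf_j(R\x)f_j(R\y)$. As $q$ is $G$-invariant, this implies $Q^+(F_j)\leqslant d\,Q^+(f_j)$. Since $\int_\Gamma F_j\,\dd\sigma\leqslant d$, we obtain
\[
Q^+(\varphi_j)\leqslant-\frac{c_0}{2d}K(\ell_j).
\]
For $j<k$, the separation of the supports gives
\[
|Q^+(\varphi_j,\varphi_k)|\leqslant K(\ell_j/4)\leqslant4H^{-1/2}\sqrt{K(\ell_j)K(\ell_k)} .
\]
By the choice of $H$, every combination $\varphi=\sum a_j\varphi_j$ satisfies
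\begin{equation}\label{Qplus}
Q^+(\varphi)\leqslant-\frac{c_0}{4d}\sum K(\ell_j)a_j^2\leqslant-\frac{c_0}{4d}\sum a_j^2 .
\end{equation}

On $G$-invariant functions, the kernel $K^-(\x-\y)$ may be replaced by $\frac1d\sum_RK^-(\x-R\y)$. The latter is Lipschitz, and $G$-invariant in each variable separately. All the $\varphi_j$ have unit mass and are supported within distance $\Lambda\ell_1$ of the orbit of $\x_0$. Hence
\[
\iint_{\Gamma\times\Gamma} K^-(\x-\y)\varphi_j(\x)\varphi_k(\y)\,\dd\sigma\,\dd\sigma=\frac1d\sum_{R\in G}K^-(\x_0-R\x_0)+O(\Lambda\ell_1).
\]
The main term does not depend on $(j,k)$. If $\sum a_j=0$, it cancels, and we get
\[
|Q(\varphi)-Q^+(\varphi)|\leqslant C(N+1)\Lambda\ell_1\sum a_j^2 .
\]
Together with \eqref{Qplus}, this shows that $Q$ is negative definite on the $N$-dimensional space $\{\sum a_j=0\}$, provided that $\ell_1$ is small in terms of $K,b,M,N,d$.
\end{proof}

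\section{Proof of the main theorems}\label{sec:proof}

\subsection{Compactness}
We first bound the angular velocity.

\begin{lemma}\label{lem:Omega}
There is $M=M(K,b)$ such that $|\Omega|\leqslant M$ for every noncircular regular V-state.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:Omega}]
Let $\psi=K*\mathbf 1_D$, so that $|\nabla\psi|\leqslant C_0$ by \eqref{P3}. Let $r_+\geqslant b$ and $r_-$ be the maximum and the minimum of $|\x|$ on $\Gamma$. At a point where $|\x|=r_+$ we have $0<q\leqslant C_0-\Omega r_+$. Thus $\Omega\leqslant C_0/b$.

Suppose now that $\Omega\leqslant-6C_0/b$. Since $\Psi$ is constant on $\Gamma$, we have $|\Omega|(r_+^2-r_-^2)\leqslant4C_0r_+$, which gives $r_-\geqslant r_+/2$. Hence on $\Gamma$
\[
q\n=|\Omega|\x-\nabla\psi,\qquad |\Omega||\x|\geqslant\tfrac12|\Omega|b\geqslant3C_0 .
\]
It follows that $q\geqslant|\Omega|b/3$ and $\n\cdot\x\geqslant|\x|/2$. The polar angle is thus increasing along the Jordan curve $\Gamma$. So $\Gamma$ is a polar graph with bounded slope, and $b/2\leqslant r_-\leqslant r_+\leqslant2b$. Consequently $\|S\|_{L^\infty\to L^\infty}\leqslant C(K,b)$. Since $qg=Sg$ and $g\neq0$, we conclude that $|\Omega|b/3\leqslant C(K,b)$.
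\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
By Lemma \ref{lem:Omega} and Proposition \ref{prop:many}, the V-states under consideration satisfy $|\Omega|\leqslant M$ and $q\geqslant\delta$ for some fixed $\delta>0$. By \eqref{P3}, we have uniformly
\[
|V(\x)-V(\y)|\leqslant C|\x-\y|^{1-\beta}\qquad\text{for }|\x-\y|\leqslant r_0 .
\]
For $\x_0\in\Gamma$, consider the open square centered at $\x_0$, with half-side $r_1$ and axes $\tau(\x_0),\n(\x_0)$. We can choose a uniform $r_1>0$ such that $|V-V(\x_0)|\leqslant\delta/10$ in this square. There, the level set $\{\Psi=\Psi(\x_0)\}$ is a single graph of slope at most $1/9$ over the whole base. The part of $\Gamma$ in the square is a nonempty, open and closed subset of this graph. Hence it is the whole graph, and $D$ occupies exactly one side of it.

In particular $|D\cap B(\x_0,r_1/2)|\geqslant cr_1^2$. Since $|D|=\pi b^2$, a maximal $r_1$-separated subset of $\Gamma$ has a bounded number of points, and the corresponding squares cover $\Gamma$. The length of $\Gamma$ is therefore bounded above, and it is at least $2\pi b$. The barycenter being $0$, the domains lie in a fixed disc.

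Let $\gamma$ be a parametrization with constant speed. The graph property gives a uniform bound $|\gamma(s)-\gamma(s')|\geqslant c\,\mathrm{dist}_\T(s,s')$. Moreover $\gamma'=|\gamma'|\,(iV/|V|)\circ\gamma$ is bounded in $C^{1-\beta}$. Along a subsequence, $\Omega$ converges and $\gamma$ converges in $C^1$ to an embedding. By the continuity of $U$, the limit satisfies \eqref{Vstate} with $q\geqslant\delta$.
\end{proof}

\subsection{Nonlinear instability}

\begin{proof}[Proof of Theorem \ref{thm:count}]
In view of Proposition \ref{prop:count}, it remains to prove (2). Let $f$ be a real $m$-fold eigenfunction for $\lambda$; it is smooth by Lemma \ref{lem:resolvent}. We look for a solution of \eqref{contour} depending on time through $z=e^{\lambda t}$.

Let $\mathbf X$ and $\mathbf Y$ be the Banach spaces of series $u=\sum_{j\geqslant2}u_jz^j$, with real $m$-fold symmetric coefficients, defined by the norms
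\[
\|u\|_{\mathbf X}\triangleq\sum_{j\geqslant2}\big(\|u_j\|_{C^{k+1}}+j\|u_j\|_{C^k}\big),\qquad
\|u\|_{\mathbf Y}\triangleq\sum_{j\geqslant2}\|u_j\|_{C^k}.
\]
For small $(\epsilon,u)\in\R\times\mathbf X$, set
\[
\Phi(\epsilon,u)\triangleq(1+\kappa h)\,\lambda z\partial_zh-\mathcal G(h),\qquad h=\epsilon fz+u .
\]
By Lemma \ref{lem:U}, $\Phi$ is analytic with values in the algebra of series with summable $C^k$ norms, and it can be evaluated at each fixed $z\in[-1,1]$. Its coefficients are therefore real and $m$-fold symmetric. The coefficient of $z^0$ is $-\mathcal G(0)=0$, and that of $z^1$ is $\epsilon(\lambda f-\cL f)=0$. So $\Phi$ takes its values in $\mathbf Y$, and
\[
\partial_u\Phi(0,0)u=\sum_{j\geqslant2}z^j\,(j\lambda-\cL)u_j .
\]
By the choice of $\lambda$, none of the numbers $j\lambda$, $j\geqslant2$, is an eigenvalue on $m$-fold functions. By Lemma \ref{lem:resolvent}, each $j\lambda-\cL$ is invertible, and \eqref{resolvent} holds for $\mu=j\lambda$ uniformly in $j\geqslant2$. This means that $\partial_u\Phi(0,0):\mathbf X\to\mathbf Y$ is an isomorphism.

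The implicit function theorem gives a small zero $(\epsilon,u)$ of $\Phi$ with $\epsilon>0$. Setting $z=e^{\lambda t}$, we obtain a solution of \eqref{contour} for $t\leqslant0$ such that
\[
h(t)=\epsilon e^{\lambda t}f+O(e^{2\lambda t})\qquad\text{in }C^{k+1}.
\]

Suppose that $\gamma_{h(t_l)}$ parametrizes $e^{i\theta_l}\Gamma$ for a sequence $t_l\to-\infty$. As $D$ is not a disc, only finitely many rotations preserve it, and we may assume that $\theta_l\to0$. Then $h(t_l)=\theta_lg+O(\theta_l^2)$, so $f$ is a multiple of $g$. This is impossible, since $\cL g=0$. Hence the patch is not a rotation of $D$ when $t$ is sufficiently negative. A translation in time and a rotation complete the proof.
\end{proof}

\subsection{The global branch}
We need a continuation of the local curve that stops only when compactness is lost among regular V-states. As in \cite{HMW}, monotonicity prevents a return to the disc. Here it is propagated by means of Lemma \ref{lem:odd}.

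Let $\mathbf X_m$ be the space of real, continuous, odd, $\frac{2\pi}m$-periodic functions. For $\vartheta\in\mathbf X_m$, the function $e^{i(s+\vartheta(s))}$ has zero mean because $m\geqslant2$. We define the closed curve $\gamma_\vartheta$ by
\[
\gamma_\vartheta'(s)=\rho\,ie^{i(s+\vartheta(s))},\qquad \int_\T\gamma_\vartheta\,\dd s=0 .
\]
When it is injective, we choose $\rho>0$ so that it encloses the area $\pi b^2$. Its image is invariant under $G_m$, and $\n=e^{i(s+\vartheta)}$. Conversely, a $G_m$-invariant $C^1$ Jordan curve surrounds the origin and meets each ray $\arg\x=j\pi/m$ exactly once, at a right angle. If it encloses the area $\pi b^2$, its constant speed parametrization starting from the positive real axis is $\gamma_\vartheta$ for a unique $\vartheta\in\mathbf X_m$. We also have $\Gamma\cap\Sigma=\gamma_\vartheta\big((0,\frac\pi m)\big)$.

On the open set
\[
\mathcal O\triangleq\big\{(\Omega,\vartheta)\in\R\times\mathbf X_m:\ \gamma_\vartheta\text{ is injective and }V\cdot\n>0\text{ on }\gamma_\vartheta(\T)\big\}
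\]
we consider, with the principal value of the argument,
\[
F(\Omega,\vartheta)\triangleq-\operatorname{Arg}\big(e^{-i(s+\vartheta)}\,V\circ\gamma_\vartheta\big)\in\mathbf X_m .
\]
The zeros of $F$ are exactly the $G_m$-invariant regular V-states, with the same topology. The map $F$ is analytic by Lemma \ref{lem:U}. Furthermore, $\vartheta-F(\Omega,\vartheta)$ is a continuous determination of the argument of $e^{-is}V\circ\gamma_\vartheta$. By \eqref{P3} it is locally bounded in $C^{1-\beta}$. Thus $F$ is locally a compact perturbation of the identity.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: the trivial solutions.} On the disc we have $Se^{ijs}=b\lambda_je^{ijs}$ for $j\geqslant1$, and $q=b(\lambda_1-\Omega)$ by \eqref{Vformula}. Thus $(\Omega,0)\in\mathcal O$ if and only if $\Omega<\lambda_1$, and then $F(\Omega,0)=0$.

Consider a variation of $\vartheta$ in the direction $\sin(js)$, where $j$ is a positive multiple of $m$. It does not change $\rho$ to first order, since the disc minimizes the perimeter. Writing the variation of the curve as $(f+if_1)e^{is}$, we find $f'-f_1=-b\sin(js)$ and $f_1'+f=0$. Hence $f=\frac{bj}{j^2-1}\cos(js)$. To first order, $F=-V\cdot\tau/q=\cL f/q$, so that
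\[
\partial_\vartheta F(\Omega,0)\sin(js)=\frac{j^2}{j^2-1}\,\frac{\Omega_j-\Omega}{\lambda_1-\Omega}\,\sin(js).
\]
Since $\Omega_m<\Omega_{2m}<\cdots<\lambda_1$, exactly one simple eigenvalue crosses $0$ at $\Omega=\Omega_m$, and it does so transversally.

Let $\mathcal S$ be the closure in $\mathcal O$ of the set of zeros with $\vartheta\neq0$, and let $\mathcal K$ be the component of $(\Omega_m,0)$ in $\mathcal S$. By the Crandall--Rabinowitz theorem \cite{CR}, $\mathcal S$ is a single curve near $(\Omega_m,0)$, tangent in the variable $\vartheta$ to $\sin(ms)$. By this uniqueness it is the curve of \cite{HXX}. By Theorem \ref{thm:Rab}, either $\mathcal K$ is not compact, or it contains a point $(\Omega,0)$ with $\Omega\neq\Omega_m$.

\emph{Step 2: propagation of monotonicity.} We transport $L$ and $T$ to $L^2(\T)$ by means of $\gamma_\vartheta$. They depend continuously, in operator norm, on the point of $\mathcal S$. Indeed, $q$ varies continuously in $C(\T)$, while the kernel of $S$ varies continuously away from the diagonal and is locally uniformly bounded by $C\,\mathrm{dist}_\T(s,s')^{-\beta}$.

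By Lemma \ref{lem:odd} and by continuity, $1$ is an eigenvalue of $T$ at every point of $\mathcal S$. The set $\{\nu_1=1\}$ is closed in $\mathcal S$. It is also open: since $\nu_1$ is simple, all the other eigenvalues remain below $1$ near a point of this set. At a trivial solution we have
\[
\nu_1=\frac{\lambda_m}{\lambda_1-\Omega},
\]
which equals $1$ exactly when $\Omega=\Omega_m$. We deduce that $\nu_1=1$ on $\mathcal K$, and that $\mathcal K$ contains no other trivial solution. So $\mathcal K$ is not compact.

By Lemma \ref{lem:odd}, $g$ has a strict sign on $\Gamma\cap\Sigma$ at each nontrivial point of $\mathcal K$. This is the sign of $|\gamma_\vartheta(0)|-|\gamma_\vartheta(\frac\pi m)|$, so it is locally constant. Therefore $\mathcal K=\mathcal K^+\cup\mathcal K^-$, where the sets $\mathcal K^\pm=\{\pm g\geqslant0\text{ on }\Gamma\cap\Sigma\}$ are closed and meet only at $(\Omega_m,0)$. The rotation by $\pi/m$ exchanges them. Each one is thus a continuous image of $\mathcal K$, hence connected, and neither is compact. Since $\mathcal M_m\subset\mathcal S$, we conclude that $\cC_m=\mathcal K^+$. In particular $\cC_m$ is closed in $\mathcal O$ and is not compact.

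\emph{Step 3: instability.} Let $N\in\N$. As $Z$ has codimension two in $H_e$, Theorem \ref{thm:count} shows that $\cN(D)\leqslant N$ implies $\ind_{G_m}\leqslant N+2$. By Theorem \ref{thm:compact}, the elements of $\cC_m$ with $\cN(D)\leqslant N$ lie in a compact subset of $\cC_m$. This proves (2). The statement (3) follows from the case $N=0$ and Theorem \ref{thm:count}-(2).

\emph{Step 4: stability near the disc.} Let $(D,\Omega)\in\mathcal M_m$ tend to $(b\D,\Omega_m)$. Since $q^{1/2}g$ spans the eigenspace of the simple eigenvalue $\nu_1$, the function $g/\|g\|_{L^2}$ converges in $L^2$ to a nonzero multiple of $\sin(ms)$. After integration, we see that the plane spanned by $1$ and $|\gamma_\vartheta|^2$ converges to the plane spanned by $1$ and $\cos(ms)$.

Thus $Z$ converges, in the sense of orthogonal projections, to the closed span of the functions $\cos(jms)$, $j\geqslant2$. On this space the limit operator satisfies $L\geqslant b(\lambda_m-\lambda_{2m})>0$. By norm continuity, $Q$ is positive on $Z$ near the bifurcation point, and $\cN=0$ there by Theorem \ref{thm:count}. This proves (1).
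\end{proof}

Changes of stability of vortex patches are classically located at the turning points of the angular impulse $\int_D|\x|^2\dd\x$, see \cite{SS,LW}. The next result shows that such degenerate points never cease to occur along the branch.

\begin{corollary}\label{cor:turning}
The V-states of $\cC_m$ for which there are $f\in Z\setminus\{0\}$ and $\alpha_0,\alpha_1\in\R$ with $Lf=\alpha_0+\frac{\alpha_1}2|\x|^2$ are not contained in any compact subset of $\cC_m$. In particular there are infinitely many of them.
\end{corollary}

Such an $f$ solves the linearized V-state equation, with $\alpha_1$ the variation of $\Omega$, and it changes neither the area nor the angular impulse to first order.

\begin{proof}[Proof of Corollary \ref{cor:turning}]
The condition means that $Q$ is degenerate on $Z$. At the other nontrivial points $\cN$ is locally constant, by Theorem \ref{thm:count} and norm continuity. Moreover $\cN$ is locally bounded on $\cC_m$. Suppose that the degenerate points and the disc lie in a compact set. Then $\cN\leqslant N$ in a neighborhood of this set, for some $N$. The set $\{\cN>N\}$ is thus open and closed in $\cC_m$, and it does not contain the disc. It is therefore empty, which contradicts Theorem \ref{thm:main}-(2).
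\end{proof}

\section{Applications to geophysical flows}\label{sec:appl}

The assumption $(\mathbf A1)$ is checked for the three models in \cite[Section 5]{HXX}. When $K(0^+)=\infty$, the assumption $(\mathbf A2)$ amounts to
\begin{equation}\label{limsup}
\limsup_{t\to0^+}\frac{t|K'(t)|}{K(t)}<1 .
\end{equation}

\subsection{2D Euler equation}
The limit in \eqref{limsup} is $0$, and $\Omega_m=\frac{m-1}{2m}$. The branch $\cC_m$ contains Burbea's patches and, after normalization of the area, the curve of \cite{HMW}. Bounded compactly supported solutions are unique by Yudovich's theorem, so Theorem \ref{thm:main} has the following consequence.

\begin{corollary}
Let $m\geqslant2$ and $k\geqslant2$. For every V-state $D$ of the noncompact branch $\cC_m$, outside a compact subset, there is $\epsilon_0>0$ with the following property. There exist $m$-fold patches of the same area, with boundaries arbitrarily close to $\partial D$ in $C^k$, whose Euler evolution satisfies
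\[
\sup_{t\geqslant0}\ \inf_{\theta\in\R}\ \|\omega(t)-\mathbf 1_{e^{i\theta}D}\|_{L^1}\geqslant\epsilon_0 .
\]
\end{corollary}

Kirchhoff's ellipses belong to $\cC_2$. For them, Remark \ref{rem:quant} recovers without computation the unbounded number of unstable modes in Love's formula.

\subsection{gSQG equation}
The quotient in \eqref{limsup} equals $\beta$. All our results thus hold for $0<\beta<1$, and each of the branches found in \cite{HH} becomes unstable. This includes the case $m=2$, for which no explicit family is available.

\subsection{QGSW equation}
As $t\to0^+$, we have $\mathbf K_0(t)\sim-\log t$ and $t\mathbf K_0'(t)\to-1$. Hence the limit in \eqref{limsup} is $0$. Theorem \ref{thm:main} applies to the branches of \cite{DHR}, for all $\varepsilon>0$, $b>0$ and $m\geqslant2$.

\section{Tools}\label{sec:tools}

\subsection{Completely monotone kernels}
By Bernstein's theorem \cite[Theorem 1.4]{SSV}, the assumption $(\mathbf A1)$ means that
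\[
-K'(t)=\int_{[0,\infty)} e^{-tx}\,\dd\mu(x)
\]
for a nonzero nonnegative measure $\mu$. Hence $K$ is decreasing, $|K'|$ is nonincreasing, and $0\leqslant tK''(t)\leqslant|K'(t/2)|$. Moreover $K$ extends holomorphically to $\operatorname{Re}t>0$, with $|K'(t)|\leqslant|K'(\operatorname{Re}t)|$. From $(\mathbf A2)$ we get, for $0<t\leqslant t_0$,
\begin{equation}\label{Kfacts}
K(t)\leqslant Ct^{-\beta},\qquad t|K'(t)|\leqslant\beta K(t),\qquad \int_0^tK(u)\,\dd u\leqslant\frac{tK(t)}{1-\beta}.
\end{equation}

\begin{lemma}\label{lem:potential}
Let $E$ be a bounded measurable set with $|E|\leqslant2\pi b^2$, and let $\psi=K*\mathbf 1_E$. The following estimates hold, with constants depending only on $K$ and $b$. For $0<r\leqslant2r_0$ and $|\x|\leqslant2r_0$,
\begin{equation}\label{P1}
\int_{|\y|<r}|\nabla K(\x-\y)|\,\dd\y+\int_{|\y|=r}K(\x-\y)\,\dd\sigma(\y)\leqslant CrK(r).
\end{equation}
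For $|\x|\leqslant r\leqslant r_0$,
\begin{equation}\label{P2}
\int_{E\cap\{|\y|>2r\}}|\nabla K(\y-\x)-\nabla K(\y)|\,\dd\y\leqslant C|\x|K(r).
\end{equation}
For $0<|\x-\x'|\leqslant r_0$,
\begin{equation}\label{P3}
\|\nabla\psi\|_{L^\infty}\leqslant C,\qquad |\nabla\psi(\x)-\nabla\psi(\x')|\leqslant C|\x-\x'|\,K(\x-\x').
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:potential}]
Since $|\nabla K|$ is radially nonincreasing, the first integral in \eqref{P1} is at most $2\pi\int_0^rt|K'(t)|\dd t$. For the second one, let $\y_*$ be a point of the circle nearest to $\x$. Then $|\x-\y|\geqslant\frac12|\y-\y_*|$, and the integral is at most $C\int_0^rK$. We conclude by \eqref{Kfacts}.

The integrand in \eqref{P2} is bounded by $C|\x||K'(|\y|/4)|/|\y|$. Its integral over $2r<|\y|<t_0$ is at most $C|\x|K(r/2)$. Its integral over $E\cap\{|\y|\geqslant t_0\}$ is at most $C|\x||E|$. This gives \eqref{P2}.

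Finally, $|\nabla\psi|\leqslant\int_{|\y|<t_0}|\nabla K|+|K'(t_0)||E|$. The second estimate in \eqref{P3} follows from \eqref{P1} and \eqref{P2}, after placing the origin at $\x'$.
\end{proof}

\begin{lemma}\label{lem:positive}
The kernel \eqref{Kodd} satisfies $K_{\mathrm{odd}}(\x,\y)>0$ for all distinct $\x,\y\in\Sigma$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:positive}]
Complete monotonicity is preserved by products and by the substitution $u\mapsto\sqrt u$, see \cite[Chapters 1 and 3]{SSV}. Hence $u\mapsto-K'(\sqrt u)/(2\sqrt u)$ is completely monotone. It tends to $0$ at infinity, so it is the Laplace transform of a nonzero nonnegative measure $\widetilde\mu$ on $(0,\infty)$. Integrating in $u$ gives
\[
K(t)-K(1)=\int_0^\infty\big(e^{-at^2}-e^{-a}\big)\frac{\dd\widetilde\mu(a)}a .
\]
As $\sum_R\det R=0$, we obtain
\[
K_{\mathrm{odd}}(\x,\y)=\int_0^\infty\sum_{R\in G_m}\det(R)\,e^{-a|\x-R\y|^2}\,\frac{\dd\widetilde\mu(a)}a .
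\]
By the method of images, the sum is $\pi/a$ times the Dirichlet heat kernel of $\Sigma$ at the time $1/(4a)$. This heat kernel is positive.
\end{proof}

\subsection{Analyticity of the contour integral}
Let $k\in\N$. We denote by $\mathbb A$ either the Banach algebra $C^k(\T;\C)$, or the Banach algebra of the series $\sum_{j\geqslant0}a_j(s)z^j$ with $\sum_j\|a_j\|_{C^k}<\infty$. We set $\mathbb A_1\triangleq\{a\in\mathbb A:\partial_sa\in\mathbb A\}$. Curves are regarded here as pairs of scalar functions. The scalar product of $\R^2$ is extended bilinearly, and the rotation by $\pi/2$ appearing in \eqref{contour} is extended as a real matrix.

\begin{lemma}\label{lem:U}
Let $\gamma_0:\T\to\R^2$ be a positively oriented $C^{k+1}$ embedding which encloses the area $\pi b^2$. The map $U$ of \eqref{Udef} extends to a holomorphic map from a neighborhood of $\gamma_0$ in $\mathbb A_1^2$ to $\mathbb A^2$. In the case of series, it commutes with the evaluation at each $z\in[-1,1]$. Moreover $U'(\gamma_0):C^1(\T;\R^2)\to C(\T;\R^2)$ is compact.
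\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:U}]
For $|\eta|\leqslant\pi$, put
\[
\Delta_\eta\gamma\triangleq\int_0^1\gamma'(\cdot+u\eta)\,\dd u,\qquad p_\eta(\gamma)\triangleq\Delta_\eta\gamma\cdot\Delta_\eta\gamma .
\]
For real curves, $|\gamma(\cdot+\eta)-\gamma|=|\eta|\sqrt{p_\eta(\gamma)}$. Translations act continuously and isometrically on $\mathbb A$, so the quadratic maps $p_\eta:\mathbb A_1^2\to\mathbb A$ are bounded uniformly in $\eta$.

The functions $p_\eta(\gamma_0)$ take their values in a fixed compact interval of $(0,\infty)$. Let $\Upsilon$ be a circle in $\{\operatorname{Re}\zeta>0\}$ surrounding this interval. Then $(\zeta-p_\eta(\gamma_0))^{-1}$ is bounded in $C^k$, uniformly for $\zeta\in\Upsilon$ and $|\eta|\leqslant\pi$. By a Neumann series, $(\zeta-p_\eta(\gamma))^{-1}\in\mathbb A$ is holomorphic in $\gamma$ and uniformly bounded in a fixed neighborhood of $\gamma_0$. We define
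\[
K\Big(|\eta|\sqrt{p_\eta(\gamma)}\Big)\triangleq\frac1{2i\pi}\oint_\Upsilon K\big(|\eta|\sqrt\zeta\big)\big(\zeta-p_\eta(\gamma)\big)^{-1}\dd\zeta .
\]
By Cauchy's formula, this agrees with the pointwise meaning of the left-hand side. For $\zeta\in\Upsilon$ we have
\[
\big|K(|\eta|\sqrt\zeta)\big|\leqslant|K(|\eta|)|+C|\eta|\,|K'(c|\eta|)|\leqslant C|\eta|^{-\beta},
\]
by \eqref{Kfacts}. Therefore
\begin{equation}\label{kernelbound}
\Big\|K\Big(|\eta|\sqrt{p_\eta(\gamma)}\Big)\Big\|_{\mathbb A}\leqslant C|\eta|^{-\beta}.
\end{equation}
Thus $U$ is an integral of holomorphic maps with an integrable bound, and it is holomorphic. The evaluation at $z$ is a continuous algebra homomorphism commuting with translations, so it commutes with $U$.

For real $\gamma$ in a small $C^1$ neighborhood of $\gamma_0$, we have $U[\gamma]=(\nabla^\perp\psi)\circ\gamma$, where $\psi$ is the stream function of the enclosed domain. By \eqref{P3}, these functions are bounded in $C^{1-\beta}$. Hence $U$ maps this neighborhood into a compact subset of $C(\T;\R^2)$. The Fr\'echet derivative of such a map is compact.
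\end{proof}

\subsection{Rabinowitz's theorem}
We use the global bifurcation theorem in the following form, see \cite{Rab} and \cite[Section II.3]{Kie}. Local compactness of the perturbation is enough, because the degree argument takes place in a small neighborhood of a component assumed to be compact.

\begin{theorem}\label{thm:Rab}
Let $X$ be a real Banach space and let $\mathcal O\subset\R\times X$ be an open set containing $(\Omega_*,0)$. Let $F:\mathcal O\to X$ be of class $C^1$, and assume the following.
\begin{enumerate}[(1)]
\item $F(\Omega,0)=0$ whenever $(\Omega,0)\in\mathcal O$.
\item Each point of $\mathcal O$ has a neighborhood whose image under $(\Omega,x)\mapsto x-F(\Omega,x)$ is relatively compact.
\item The operator $\partial_xF(\Omega,0)$ is invertible for $\Omega\neq\Omega_*$ close to $\Omega_*$, and the total algebraic multiplicity of its negative eigenvalues changes parity at $\Omega_*$.
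\end{enumerate}
Then $(\Omega_*,0)$ belongs to the closure in $\mathcal O$ of $\{F=0,\ x\neq0\}$. Its connected component in this closure either is not compact, or contains a point $(\Omega,0)$ with $\Omega\neq\Omega_*$.
\end{theorem}

\end{document}
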